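# Soliton resolution without symmetry for the energy-critical inhomogeneous wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\partial_t^2u-\Delta u=|x|^{-b}|u|^{4-2b}u$ in $\mathbb R^3$, for $0<b<3/2$. We prove that every solution bounded in the energy space approaches, continuously in time, a free wave plus a sum of decoupled stationary solutions. Both global solutions and finite-time blow-up are covered. No symmetry, smallness or nondegeneracy is assumed. The main step is a Liouville theorem: a bounded solution that radiates in neither time direction is stationary.

## 1. Introduction

Fix $0<b<3/2$ and $p=5-2b\in(2,5)$. We study real solutions of
$$\Box u=F(u):=|x|^{-b}|u|^{p-1}u,\qquad x\in\mathbb R^3, \tag{1.1}$$
where $\Box=\partial_t^2-\Delta$. The case $b=1$ is the wave analogue of the Schrödinger equation studied by Guzmán and Murphy [GM].

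Write $\vec u=(u,u_t)$, $\mathcal H=\dot H^1\times L^2$ and $f_\lambda=\lambda^{-1/2}f(\cdot/\lambda)$. Let $S(t)$ be the free wave group on $\mathcal H$. For $D\subset\mathbb R^{1+3}$ put
$$\|u\|_{X(D)}=\big\|1_D|x|^{-b/p}u\big\|_{L^p_tL^{2p}_x},\qquad \|G\|_{N(D)}=\|1_DG\|_{L^1_tL^2_x},$$
so that $\|F(u)\|_N=\|u\|_X^p$.

A *strong solution* is continuous in $\mathcal H$ and lies in $X$ on compact time intervals. A *weak solution* on an interval $I$ is a distributional solution such that $\vec u$ is bounded and weakly continuous in $\mathcal H$, and $u\in X(I'\times\{|x|>r\})$ for all compact $I'\subset I$ and all $r>0$.

### Results

**Theorem 1 (soliton resolution).** Let $u$ be a strong solution with maximal forward interval $[0,T_+)$, $T_+\le\infty$, and suppose that $\sup_{t<T_+}\|\vec u(t)\|_{\mathcal H}<\infty$. There is a free wave $v$ with the following property. **Every** sequence $t_n\to T_+$ has a subsequence along which
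$$\vec u(t_n)=\vec v(t_n)+\sum_{j=1}^J\big(Q^j_{\lambda_n^j},0\big)+o_{\mathcal H}(1).$$
Here $J\ge0$, the $Q^j\in\dot H^1\setminus\{0\}$ solve $-\Delta Q=F(Q)$, and
$$\lambda_n^1\ll\dots\ll\lambda_n^J\ll\min(t_n,T_+-t_n).$$

In particular, the distance from $\vec u(t)-\vec v(t)$ to the set of multi-bubble configurations tends to zero as $t\to T_+$. The list of profiles is allowed to depend on the sequence, as in the continuous-in-time bubbling theorem for the harmonic map heat flow [JLS].

**Theorem 2 (Liouville theorem).** Let $U$ be a weak solution on $\mathbb R$ such that $S(-t)\vec U(t)\rightharpoonup0$ in $\mathcal H$ as $t\to+\infty$ and as $t\to-\infty$. Then $U$ is independent of $t$.

**Corollary 3.** A strong solution whose full trajectory is precompact in $\mathcal H$ modulo scaling is stationary.

### Previous results

For $b>0$, the work we know of concerns well-posedness and small-data asymptotics; see [Cu] and its references. We know of no large-data resolution theorem for (1.1), even along one sequence of times.

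For $b=0$, resolution is known for radial solutions [DKM1, DKM2, JL]. Without symmetry, the relevant results are the following.

- Duyckaerts, Jia, Kenig and Merle [DJKM] proved resolution along one sequence of times.
- Collot, Duyckaerts, Kenig and Merle [CDKM] obtained resolution for all times for compactly supported data with at most two ground-state profiles of distinct velocities.
- Chen, Holmer and Shen [CHS] obtained it for a single nondegenerate profile. They also showed that resolution with profiles fixed independently of the time sequence is false.
- The analogue of Corollary 3 was proved in [DKM3] under a nondegeneracy hypothesis.
- The preprint [P] studies prescribed-time and conformal resolution for forward-global solutions. We have not had access to its full text.

We use none of these theorems and make no claim about $b=0$. Theorems 1 and 2 allow any number of bubbles, which may be nonradial, sign-changing and degenerate.

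### Method

The starting point is the key idea of [GM]: a wave concentrated far from the origin, relative to its own scale, does not feel the nonlinearity. Here this is Lemma 2.1. It forces all bubbles to be concentric and reduces Theorem 1 to Theorem 2.

To prove Theorem 2 we follow the largest scale at which $U$ is not small. Multipole estimates and unique continuation show that this scale is $O(|t|^\alpha)$ for some $\alpha<1$. An analogue of Sundman's inequality from celestial mechanics then shows that it is bounded, and the virial identity finishes the proof.

Several tools are borrowed. Lemma 3.1 is a form of the channels of energy method [DKM1, KLLS, CL]. The exclusion of self-similar solutions follows Kenig and Merle [KM]. The use of virial identities to rule out returns is inspired by [JL].

**Notation.** Constants may depend on $b$ and on the bound $M$ for the $\mathcal H$ norm. We set
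$$\Gamma(t_0,R)=\{|x|>R+|t-t_0|\},\qquad \|(f_0,f_1)\|_R^2=\int_{|x|>R}|\nabla f_0|^2+f_1^2,$$
$$e_w(t,R)^2=\int_{R<|x|<2R}|\nabla_{t,x}w|^2+|x|^{-2}w^2 .$$
By Hardy's inequality, $\|\vec w(t)\|_R^2\simeq\sum_{i\ge0}e_w(t,2^iR)^2$. The projections onto spherical harmonics of degree $<L$ and $\ge L$ are $\Pi_{<L}$ and $\Pi_{\ge L}$. The spherical mean is $\bar w=\Pi_{<1}w$.

## 2. The equation away from the origin

Let $q=6p/(p-2)>10$ and $\sigma=\frac1{2p}-\frac1q=\frac b{3p}>0$. We have
$$\|\vec w\|_{L^\infty\mathcal H}+\|w\|_{L^pL^q}+\|w\|_X\lesssim\|\vec w(0)\|_{\mathcal H}+\|\Box w\|_N. \tag{2.1}$$
Indeed, the Strichartz estimates [GV] control $L^p\dot B^{3/r-3/q}_{r,2}$ for $r<q$ close to $q$. This Besov space embeds in the Lorentz space $L^{q,2}$, and $|x|^{-b/p}\in L^{1/\sigma,\infty}$.

Estimate (2.1) gives the usual local theory. By finite speed of propagation it also holds in $\Gamma(t_0,R)$, with data norm $\|\vec w(t_0)\|_R$.

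If $D\subset\{R<|x|<2R\}$ has time slices of measure $O(hR^2)$, Hölder's inequality gives
$$\|w\|_{X(D)}\lesssim (h/R)^\sigma\|w\|_{L^pL^q(D)}. \tag{2.2}$$

**Lemma 2.1.** Let $u$ be a weak solution on $I$. All sets below are intersected with $I\times\mathbb R^3$.

(a) If $|I'|\le R$, the $L^pL^q$ and $X$ norms of $u$ on $I'\times\{|x|>R\}$ are $O(1)$. Moreover,
$$\|u\|_{L^pL^q(I'\times\{R<|x|<2R\})}\lesssim\sup\{e_u(t,r):t\in I',\ R/2\le r\le2R\}.$$

(b) If $h\lesssim R$ and $t_0\in\mathbb R$, the $X$ norm of $u$ on $\{|x|>R,\ ||x|-|t-t_0||<h\}$ is $O((h/R)^\sigma)$.

(c) For $t_0\in I$ and $B_j=\Gamma(t_0,0)\cap\{2^j<|x|<2^{j+1}\}$,
$$\|u\|_{X(\Gamma(t_0,0))}^2+\sum_{j\in\mathbb Z}\|u\|_{X(B_j)}^2\lesssim1 .$$

(d) A sequence of weak solutions on $\mathbb R$ with a common bound has a subsequence converging to a weak solution $u$ in the following sense: $\vec u_n(t)\rightharpoonup\vec u(t)$ for each $t$, $u_n\to u$ in $X$ on compact subsets of $\{x\neq0\}$, and $F(u_n)\to F(u)$ in $L^1_{\rm loc}$.

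*Proof.* (a) Scale to $R=1$. Let $D=\Gamma(t_1,\frac12)\cap\{|t-t_1|<\tau\}$ and $y=\|u\|_{L^pL^q(D)}$, which is finite by (2.1). For some $\theta\in(0,1]$,
$$\|u\|_{X(D)}\lesssim(\tau^{1/p}M)^\theta y^{1-\theta}.$$
For $p\ge3$ this is interpolation between $L^6$ and $L^q$. For $p<3$ it holds with $\theta=1$, because $|x|^{-b/p}\in L^{6p/(3-p)}(|x|>\frac12)$. Now (2.1) and continuity in $\tau$ bound $y$ for some $\tau=\tau(M)$. This proves the first claim.

If the supremum in the second claim is small, cut off the data and use the small-data bootstrap from (2.1) in domains of dependence of duration $R/8$. Otherwise use the first claim.

(b) Combine (a) and (2.2), and sum over dyadic annuli.

(c) Take $t_0=0$. Choose $0=R_0<\dots<R_m=\infty$, with $m\lesssim1$, so that the integral of $|\nabla_{t,x}u(0)|^2+|x|^{-2}u(0)^2$ over each annulus $R_i<|x|<R_{i+1}$ is small.

The small-data bootstrap controls $u$ on the set where $[|x|-|t|,|x|+|t|]\subset[2R_i,R_{i+1}/2]$. For $i=0$, run it in $\Gamma(0,\eta)$ and let $\eta\to0$. Every other point of $\Gamma(0,0)$ satisfies $|x|\ge R_i/4$ and $|x|-|t|\le2R_i$ for some $0<i<m$, so (b) applies. This bounds the first term.

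In $\Gamma(0,0)$ write $u=\sum_k w_k$, where $\Box w_k=1_{B_k}F(u)$ and the data of $w_k$ are those of $u$ smoothly localized to $|x|\simeq2^k$. Let $a_k$ be the right side of (2.1) for $w_k$. The Hardy and Minkowski inequalities give $\sum a_k^2\lesssim1$. The function $w_k$ vanishes on $B_j$ if $k>j+3$. By Huygens' principle it is supported in $||x|-|t||\lesssim2^k$. Thus (2.2) gives $\|w_k\|_{X(B_j)}\lesssim2^{-\sigma|j-k|}a_k$, and Young's inequality concludes.

(d) The Arzelà–Ascoli and Rellich theorems give the weak convergence, and convergence in $C_tL^2_{\rm loc}$. Interpolate with (a), using $2p<q$. Near the origin use $\int_{|x|<r}|F(u_n)|\,dx\lesssim r^{1/2}$. ∎

Let $\varphi$ be a free wave with $C_c^\infty$ data. Then $\frac d{dt}\langle\vec u,\vec\varphi\rangle_{\mathcal H}=\int F(u)\varphi_t$. For $t,t'$ of the same sign, with $|t'|\ge|t|$ large, Huygens' principle and (b) give
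$$\big|\langle\vec u,\vec\varphi\rangle(t')-\langle\vec u,\vec\varphi\rangle(t)\big|\le C_\varphi|t|^{-p\sigma}. \tag{2.3}$$

Let $\mathcal N$ be the set of solutions as in Theorem 2 with bound $M$. It is invariant under scaling and time translation. By (2.3) it is closed under the convergence in (d), and hence sequentially compact. We take $M$ so large that $\mathcal N$ contains the stationary solution
$$W=\Big(1+\frac{|x|^{2-b}}{3-b}\Big)^{-1/(2-b)} .$$

## 3. Estimates for nonradiative solutions

In this section $Z$ is an element of $\mathcal N$ or a difference of two elements, and $G=\Box Z$.

We use the Lax–Phillips translation representation [LP, Ch. IV]. It is a unitary map $f\mapsto g$ from $\mathcal H$ onto $L^2(\mathbb R\times S^2)$, commuting with rotations, such that the free wave with data $f$ is
$$\varphi(t,x)=c_0\int_{S^2}g(x\cdot\omega-t,\omega)\,d\omega. \tag{3.1}$$
Let $\pi_R$ and $\pi^\pm$ be the projections on $\mathcal H$ that multiply $g(s,\omega)$ by $1_{|s|<R}$ and $1_{\pm s>0}$.

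**Lemma 3.1.** For $L,K\ge1$,
$$e_{\Pi_{<L}Z}(t,R)\le C_LK^{L-1/2}\Big(e_{\Pi_{<L}Z}(t,KR)+\|G\|_{N(\Gamma(t,R))}\Big), \tag{3.2}$$
$$\|\partial_{t,r}(r\bar Z)(t)\|_{L^2((R,\infty),dr)}\lesssim\|G\|_{N(\Gamma(t,R))}. \tag{3.3}$$
For each $U\in\mathcal N$ there is $\gamma>0$ such that, for all $L$ and all $R\ge1$,
$$\beta_L(R):=\|\Pi_{<L}\vec U(0)\|_R+\|F(U)\|_{N(\Gamma(0,R))}\le C_{L,U}R^{-\gamma}. \tag{3.4}$$

*Proof.* Take $t=0$. If $g$ is supported in $\pm s\ge R\ge0$, then $\varphi$ vanishes for $\pm t\ge0$, $|x|<R+|t|$. Since $Z$ does not radiate,
$$\langle\vec Z(0),f\rangle=-\int_0^{\pm\infty}\!\!\int G\varphi_t\,dx\,dt. \tag{3.5}$$
Hence
$$\|(1-\pi_R)\vec Z(0)\|_{\mathcal H}\le\|G\|_{N(\Gamma(0,R))}. \tag{3.6}$$

Suppose $g=g_0(s)Y(\omega)$ is supported in $|s|\le R$, with $Y$ a spherical harmonic of degree $\ell$. For $r>R+|t|$, the Funk–Hecke formula gives
$$\varphi=2\pi c_0\,Y\,r^{-1}\int g_0(s)P_\ell\big((s+t)/r\big)\,ds,$$
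where $P_\ell$ is the Legendre polynomial. So on $|x|>R$, the pair $h=\Pi_{<L}\pi_R\vec Z(0)$ is a linear combination of the pairs $(r^{-1-j}Y,0)$ and $(0,r^{-2-j}Y)$, with $0\le j<L$ and $\deg Y<L$. Its radial part is a multiple of $(1/r,0)$. Equivalence of norms in finite dimension gives
$$e_h(R)\le C_LK^{L-1/2}e_h(KR),\qquad \|h\|_{KR}\le C_LK^{-1/2}\|h\|_{\mathcal H}. \tag{3.7}$$
Together with (3.6), these facts prove (3.2) and (3.3).

For (3.4), let $\xi(R)=\|U\|_{X(\Gamma(0,R))}$, which tends to $0$ by Lemma 2.1(c). Let $\varphi$ have data $\pi_R\vec U(0)$. The integrand in (3.1) is supported on a set of measure $O(R/|x|)$. By Cauchy–Schwarz,
$$\|\varphi(t)\|_{L^2(r<|x|<2r)}\lesssim r(R/r)^{1/2}.$$
Interpolating with the $L^pL^q$ bound on each dyadic piece of $\Gamma(0,R^2)$, we get $\|\varphi\|_{X(\Gamma(0,R^2))}\lesssim R^{-\gamma_0}$ for some $\gamma_0>0$. By (2.1), (3.6) and $p>2$, for $R\ge R_0$ large,
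$$\xi(R^2)\le C\big(R^{-\gamma_0}+\xi(R)^p\big)\le\tfrac12R^{-\gamma_0/2}+\tfrac12\xi(R)^2 .$$
Choose $0<\gamma_1\le\gamma_0/4$ with $\xi(R_0)\le R_0^{-\gamma_1}$. By induction, $\xi(R)\le R^{-\gamma_1}$ for $R=R_0^{2^i}$. By monotonicity, $\xi(R)\lesssim R^{-\gamma_1/2}$. Finally, (3.6) and (3.7) give $\|\Pi_{<L}\vec U(0)\|_{R^2}\le C_LR^{-1/2}+\xi(R)^p$. ∎

**Lemma 3.2.** Let $c_1=1/100$ and $\Sigma=\{|x|>c_1,\ ||x|-|t||<10\}$. For $L\ge0$,
$$e_{\Pi_{\ge L}Z}(0,1)\le C_L\Big(\int_{|t|<10}\int_{|x|<c_1}|x|^L|G|\,dx\,dt+\|G\|_{N(\Sigma)}\Big).$$

*Proof.* Define the retarded and advanced potentials
$$E_\pm G(t,x)=\int\frac{G(t\mp|x-y|,y)}{4\pi|x-y|}\,dy .$$
We first show that $Z=E_+G=E_-G$. Pair the equation with $\varphi=E_\mp\psi$, where $\psi$ is a test function. The integral $\iint G\varphi$ converges by Lemma 2.1(b). For large $|t|$, the boundary term $\int Z_t\varphi-Z\varphi_t$ is zero or a fixed continuous linear functional of $S(-t)\vec Z(t)$. It therefore tends to zero.

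Write $\Pi=\Pi_{\ge L}$, $G_0=1_{|x|<c_1}G$ and $G_1=G-G_0$. Let $\zeta$ be a smooth cutoff supported in $\{|t|<1,\ |x-x_0|<c_1\}$, where $\frac12\le|x_0|\le3$. Huygens' principle and the energy estimate give
$$\|\zeta E_\pm\Pi G_1\|_{H^1(\mathbb R^4)}\lesssim\|G\|_{N(\Sigma)}.$$
The space-time Fourier transform of $\zeta E_\pm\Pi G_0$ equals $\iint(\Pi_y\mathcal K_\pm)\,G_0(s,y)\,dy\,ds$, where
$$\mathcal K_\pm(\tau,\xi;s,y)=\int\frac{\zeta(s\pm|x-y|,x)}{4\pi|x-y|}\,e^{-i\tau(s\pm|x-y|)-i\xi\cdot x}\,dx .$$
This kernel vanishes for $|s|>10$.

On the set $\{\pm\tau\,\xi\cdot x_0\ge0\}$, the phase gradient $\xi\pm\tau\frac{x-y}{|x-y|}$ has length at least $\frac12|(\tau,\xi)|$. There, integration by parts gives $|\partial_y^\kappa\mathcal K_\pm|\le C_\kappa\langle\tau,\xi\rangle^{-10}$ for every multi-index $\kappa$. The projection $\Pi$ kills polynomials of degree $<L$ and is bounded on $L^\infty(S^2)$. Taylor expansion at $y=0$ therefore gives, on the same set,
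$$|\Pi_y\mathcal K_\pm|\le C_L|y|^L\langle\tau,\xi\rangle^{-10}.$$

Use $Z=E_+G$ on one half of frequency space and $Z=E_-G$ on the other. This bounds $\|\zeta\Pi Z\|_{H^1}$ by the right side of the lemma. By a finite covering, the same bound holds for the $H^1$ norm of $\Pi Z$ on $\{|t|<\frac12,\ \frac12<|x|<3\}$. The local energy estimate, started from a suitable time in $(-\frac14,0)$, gives the bound at $t=0$. ∎

Taking $L=0$ and using Lemma 2.1(b),(d), we obtain:
$$U_n\to U\text{ in }\mathcal N\quad\Longrightarrow\quad e_{U_n-U}(t,R)\to0\ \text{ for all }t,R. \tag{3.8}$$

## 4. The outer scale

Fix $\nu$ with $1<\nu<\min(3/2,p/2)$. For $U\in\mathcal N$ and a small $\delta=\delta(M)$, define
$$\rho(t)=\sup\{R:e_U(t,R)\ge\delta\},\qquad \rho^*(s)=\sup_{|t|\le s}\rho(t),$$
with $\sup\emptyset=0$. If $\rho(t)>0$, then $e_U(t,\rho(t))=\delta$. By (2.1) and Lemma 2.1(c),
$$\sup_t\|\vec U(t)\|_{R+|t|}\to0\quad\text{as }R\to\infty. \tag{4.1}$$
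In particular $\rho(t)\le|t|+C_U$.

A *majorant* is a function $\mu(s)=\lambda\max(1,s/T)^\alpha\ge\rho^*(s)$, with $\lambda,T>0$ and $0\le\alpha\le1$. Given a majorant, put
$$A(k)=\sup\{e_U(t,R):R\ge k\mu(|t|+R)\}.$$
Define $A_{<L}$ and $A_{\ge L}$ in the same way from the projections of $U$. The function $A$ is bounded and nonincreasing, and $A(1)\le\delta$.

Apply Lemma 3.2, translated to time $t$ and rescaled to radius $R$. For the inner term, use
$$\int_{r<|x|<2r}|x|^L|F(U(t'))|\,dx\lesssim r^{L+1/2}e_U(t',r)^p.$$
For the outer term, use (2.2) and Lemma 2.1(a) on dyadic annuli. Since $\mu(Ks)\le K\mu(s)$ for $K\ge1$, we obtain, for an absolute constant $c>0$,
$$A_{\ge L}(k)\le C_L\sum_{i\ge0}2^{-i(L+1/2)}A(c2^{-i}k)^p. \tag{4.2}$$

**Lemma 4.1.** If $\delta$ is small, then, uniformly in $U$ and in the majorant $\mu=\mu(|t|+R)$,
$$e_U(t,R)\lesssim(\mu/R)^{1/2},\qquad e_{U-\bar U}(t,R)\lesssim(\mu/R)^\nu. \tag{4.3}$$
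If $\alpha<1$, then also
$$\|U\|_{X(\Gamma(t,R))}\lesssim_\alpha(\mu/R)^{1/2},\qquad\|\partial_{t,r}(r\bar U)(t)\|_{L^2(R,\infty)}\lesssim_\alpha(\mu/R)^{p/2}. \tag{4.4}$$
In particular, $\rho\equiv0$ implies $U=0$.

*Proof.* For $\eta>0$ let $B_\eta=\sup_kA(k)/(k^{-1/3}+\eta)<\infty$. Take $L=0$ in (4.2). The terms with $c2^{-i}k<1$ sum to $O(k^{-1/2})$. In the other terms, $A^p\le\delta^{p-1}A$. Thus $B_\eta\le C+C\delta^{p-1}B_\eta$. Absorbing the last term and letting $\eta\to0$ gives $A(k)\lesssim k^{-1/3}$.

Since $p/3>1/2$, inserting this in (4.2) gives $A(k)\lesssim k^{-1/2}$. Inserting that bound with $L=1$ gives $A_{\ge1}(k)\lesssim k^{-\nu}$. Lemma 2.1(a), dyadic summation and (3.3) give (4.4). For the last claim let $\lambda\to0$. ∎

**Virial identities.** Put
$$P=\frac{|x|^{-b}|U|^{p+1}}{p+1},\qquad\mathcal E=\tfrac12|\nabla_{t,x}U|^2-P,\qquad\Lambda=x\cdot\nabla+\tfrac12 .$$
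Away from $x=0$ the usual multiplier identities hold, because $\Box U$ is locally in $L^1L^2$ there.

Such an identity can be integrated across $x=0$ if its spatial flux is
$$O(|x|)\big(|\nabla_{t,x}U|^2+|x|^{-2}U^2+P\big). \tag{4.5}$$
Indeed, the error from cutting out $|x|<\eta$ then tends to zero by dominated convergence. We never use conservation of energy, which is not known for weak solutions.

Let $\chi\in C_c^\infty$ be radial and equal to $1$ near $0$, and let $\phi(r)=\int_0^r2r'\chi(r')\,dr'$. Set
$$\mathcal I(U)=\int\phi\,\mathcal E-\tfrac12\chi U^2,\qquad V_\chi=\int\chi U_t\Lambda U .$$
The multipliers $\phi U_t$ and $\chi\Lambda U$ have fluxes satisfying (4.5). They give
$$\frac{d\mathcal I}{dt}=-2V_\chi,\qquad \frac{dV_\chi}{dt}=-\int\chi U_t^2+\Omega(U), \tag{4.6}$$
where
$$\Omega(U)=\int r\chi'\Big(\tfrac12|\nabla U|^2-U_r^2-\tfrac12U_t^2-\frac{UU_r}{2r}-P\Big).$$

**Lemma 4.2.** If $\rho^*$ is bounded, then $U$ is stationary.

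*Proof.* Scale so that $\mu\equiv1$ is a majorant. On $R<|x|<2R$, Lemma 4.1 gives $\|U_t\|_2\lesssim R^{-\nu}$ and $\|\Lambda U\|_2\lesssim R^{1/2}$. So $V=\int U_t\Lambda U$ converges absolutely, and
$$|V|\lesssim\sum_{R\text{ dyadic}}R^{1/2}\min(\|U_t\|_2,R^{-\nu})\lesssim\|U_t\|_2^{1-1/(2\nu)}.$$
Letting $\chi\to1$ in (4.6) gives $V'=-\|U_t\|_2^2$. As $V$ is bounded, $\int_{\mathbb R}\|U_t\|_2^2\,dt<\infty$. Hence $V\to0$ along sequences tending to $+\infty$ and to $-\infty$. Since $V$ is monotone, $V=0$, and so $U_t=0$. ∎

It remains to show that $\rho^*$ is always bounded.

## 5. The outer scale is $O(s^\alpha)$ for some $\alpha<1$

**Lemma 5.1.** Let $U\in\mathcal N$. There is no sequence $T_n\to\infty$ with all three of the following properties:

1. $\epsilon_n=\rho^*(T_n)/T_n$ is positive and tends to $0$.
2. $\rho^*(s)\le2\epsilon_ns$ for $s\ge T_n$.
3. For each $L$, we have $\beta_L(T_n)\le\epsilon_n^L$ for all large $n$.

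*Proof.* Suppose there is such a sequence. Fix $L\ge1$, take $n$ large and drop the index. Use the majorant $\mu(s)=2\epsilon\max(s,T)$. Then $A(k)=0$ for $k>1/\epsilon$, so $B=\sup_k k^LA(k)$ is finite. We claim that $B\le C_L$.

Let $R\ge k\mu(|t|+R)$ and $m=\max(|t|,T)$. Points $(t',x)\in\Gamma(t,R)\setminus\Gamma(0,T)$ satisfy $0<|x|-|t'-t|\le2m$. Consider the contribution of $|x|\simeq r=2^iR$ to the $N$ norm of $F(U)$ on this set. By Lemma 2.1(a) and (2.2), it is $O(A(c2^ik)^p)$ if $r\le m$, and $O((m/r)^{p\sigma}A(ck)^p)$ if $r>m$. Therefore
$$\|F(U)\|_{N(\Gamma(t,R))}\lesssim\epsilon^L+\sum_{i\ge0}A(c2^ik)^p .$$

Let $K\ge2$. If $KR\le m$, then $e_U(t,KR)\le A(Kk/2)$. Otherwise $2KR\ge|t|+T$, and the energy estimate in $\Gamma(0,T)$ gives $e_{\Pi_{<L}U}(t,2KR)\lesssim\epsilon^L$. In both cases (3.2) yields
$$A_{<L}(k)\le C_LK^{L-1/2}\Big(A(Kk/2)+\epsilon^L+\sum_{i\ge0}A(c2^ik)^p\Big).$$
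Add (4.2). For $k_0\le k\le1/\epsilon$ we obtain
$$k^LA(k)\le C_LK^{-1/2}B+C_{L,K}+C_{L,K}B\sum_{i\in\mathbb Z}2^{-|i|/2}A(c2^ik_0)^{p-1}.$$
By Lemma 4.1, the last sum tends to $0$ as $k_0\to\infty$, uniformly in $n$. Choose $K$ and then $k_0$ so that the total coefficient of $B$ is at most $\frac12$. For $k\le k_0$ use the boundedness of $A$. This proves the claim.

Choose $|t_n|\le T_n$ with $\lambda_n:=\rho(t_n)\ge\frac12\rho^*(T_n)$. A subsequence of $\lambda_n^{1/2}U(t_n+\lambda_nt,\lambda_nx)$ converges to some $Q\in\mathcal N$. By (3.8) and the claim,
$$e_Q(0,1)=\delta,\qquad e_Q(t,R)\le C_LR^{-L}\quad\text{for all }t,R,L .$$
By Lemma 4.2, $Q$ is stationary.

The elliptic equation is subcritical on annuli. So $Q$ is locally bounded away from $0$, and $|Q|\le C_L|x|^{-L}$ for $|x|\ge1$. The Kelvin transform $|x|^{-1}Q(x/|x|^2)$ solves the same equation and vanishes to infinite order at $0$. It thus solves a linear Schrödinger equation on $\mathbb R^3$ with a locally bounded potential. By strong unique continuation [A] it vanishes identically. This contradicts $e_Q(0,1)=\delta$. ∎

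A *blow-down* of $U$ is a limit in $\mathcal N$ of $\lambda_n^{1/2}U(\lambda_nt,\lambda_nx)$ with $\lambda_n\to\infty$. By (4.1), every blow-down vanishes for $|x|>|t|$. Moreover,
$$\text{if all blow-downs of $U$ vanish, then }\rho^*(s)=o(s). \tag{5.1}$$
Indeed, if $\rho(t_n)\simeq|t_n|\to\infty$, then $\lambda_n=|t_n|$ gives a nonzero blow-down by (3.8).

**Lemma 5.2.** If $U\in\mathcal N$ vanishes for $|x|>|t|$, then $U=0$.

*Proof.* **Step 1: a monotonicity formula.** Put
$$a=(t^2-|x|^2)^{-1/2},\qquad\Theta=tU_t+\Lambda U,\qquad\mathcal L=\tfrac12U_t^2-\tfrac12|\nabla U|^2+P.$$
The equation gives
$$\partial_t(\Theta U_t)-\operatorname{div}(\Theta\nabla U)=(t\partial_t+x\cdot\nabla+3)\mathcal L.$$
Hence, for $0<|x|<t$,
$$\partial_t\Big[a(t\mathcal E+U_t\Lambda U)-\tfrac14ta^3U^2\Big]-\operatorname{div}\Big[a\Theta\nabla U+x\big(a\mathcal L+\tfrac14a^3U^2\big)\Big]=-a^3\Theta^2 .$$
Subtract the identity $\partial_t\mathcal E-\operatorname{div}(U_t\nabla U)=0$. Since $ta=1$ at $x=0$, the resulting flux satisfies (4.5).

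Apply this, for $t\ge\eta>0$, to $U(t-\eta)$. This solution is supported in $|x|\le t-\eta$, and we temporarily call it $U$. We get $H'=-\int a^3\Theta^2$, where
$$H(t)=\int a(t\mathcal E+U_t\Lambda U)-\tfrac14ta^3U^2-\mathcal E .$$
For $t\in[\eta,2\eta]$ the support lies in $|x|\le t/2$, so $|H|\lesssim1$.

For a lower bound, let $d=t-|x|$. Hardy's inequality in the ball $|x|<t$ gives $\|U/d\|_2\lesssim1$. Also $a\le d^{-1}$, $ta^3\le d^{-2}$, and $\frac t2|\nabla_{t,x}U|^2+U_t\,x\cdot\nabla U\ge0$. Thus
$$H(t)\ge-C-Ct\|F(U(t))\|_{L^2(|x|>t/2)}.$$
By Lemma 2.1(a), $H\ge-C$ along a sequence $t\to\infty$, with $C$ independent of $\eta$. Since $a\ge1/t$, letting $\eta\to0$ and using Fatou's lemma gives, for the original $U$,
$$\int_0^\infty\!\!\int t^{-3}\Theta^2\,dx\,dt<\infty .$$

**Step 2: blow-downs vanish.** The last integral is scale invariant. Hence any blow-down has $\Theta=0$ for $t>0$, and equals $t^{-1/2}w(x/t)$ there. Here $w\in H_0^1(\{|y|<1\})$, and $w\in L^q(|y|>\frac12)$ by Lemma 2.1(a).

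Identify $y$ with $(y,z)\in S^3$, where $z=\sqrt{1-|y|^2}$. The surface measure $d\varsigma$ satisfies $dy=z\,d\varsigma$. The equation becomes
$$-\Delta_{S^3}w+\tfrac34w=|y|^{-b}|w|^{p-1}w\qquad(z>0).$$
Hardy's inequality gives $\int w^2z^{-3}d\varsigma<\infty$. Near the equator,
$$\int|w|^{\frac12+\frac{3q}4}d\varsigma\le\Big(\int w^2z^{-3}d\varsigma\Big)^{1/4}\Big(\int|w|^qz\,d\varsigma\Big)^{3/4}<\infty,$$
so $w\in L^8(d\varsigma)$ there.

Extend $w$ by zero to $z<0$. Cutting off a test function at $z\simeq\eta$ produces an error $O(\eta^{-2}\int_{0<z<2\eta}|w|\,d\varsigma)$. This tends to zero by Cauchy–Schwarz and the Hardy bound. So the extension is a distributional solution across the equator.

Since $8>\max(p,\frac32(p-1))$, the elliptic bootstrap shows that $w$ is bounded near the equator. By subcriticality it is locally bounded away from the north pole. It vanishes for $z<0$, so unique continuation gives $w=0$. The same argument applies to $t<0$.

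**Step 3.** By (5.1), $\rho^*(s)=o(s)$. If $U\ne0$, then $\rho^*$ is eventually positive. Choose $T_n\ge n$ with $\rho^*(T_n)/T_n\ge\frac12\sup_{s\ge n}\rho^*(s)/s$. Since $\beta_L\equiv0$, this contradicts Lemma 5.1. ∎

**Proposition 5.3.** For each $U\in\mathcal N$ there is $\alpha<1$ such that $\rho^*(s)=o(s^\alpha)$.

*Proof.* By Lemma 5.2 and (5.1), $\rho^*(s)=o(s)$. If the claim fails, there are $s_n\to\infty$ with $\rho^*(s_n)/s_n\ge s_n^{-1/n}$. Choose $T_n\ge s_n$ with
$$\epsilon_n:=\rho^*(T_n)/T_n\ge\tfrac12\sup_{s\ge s_n}\rho^*(s)/s.$$
Then $\epsilon_n\ge\frac12T_n^{-1/n}$. By (3.4), $\beta_L(T_n)\le\epsilon_n^L$ for large $n$. This contradicts Lemma 5.1. ∎

## 6. Proof of Theorem 2

By Lemma 4.2 it suffices to show that $\rho^*$ is bounded. Suppose it is not. Take $\alpha\in(0,1)$ from Proposition 5.3. By nearly maximizing $s^{-\alpha}\rho^*(s)$ over $s\ge n$, choose $\tau_n\to\infty$ with
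$$\rho^*(s)\le2\rho^*(\tau_n)(s/\tau_n)^\alpha\qquad(s\ge\tau_n).$$
Put
$$\lambda_n=\rho^*(\tau_n)\to\infty,\qquad T=T_n=\tau_n/\lambda_n\to\infty,\qquad U_n=\lambda_n^{1/2}U(\lambda_nt,\lambda_nx).$$
Then $U_n$ has the majorant $2\max(1,s/T)^\alpha$, and $\|\vec U_n(0)\|_R\to0$ for every $R>0$.

We work on $|t|\le mT$, for an arbitrary fixed $m\ge1$. Constants may depend on $m$ unless we say otherwise.

**Step 1: removing the $1/|x|$ tail.** By (4.3), $|\bar U_n(0,T)|\lesssim T^{-1}$. Also $W_\kappa(T)\simeq\kappa^{1/2}/T$ for $\kappa\le T$. So we can choose $W^n=\pm W_{\kappa_n}$, with $0\le\kappa_n\lesssim1$ and the convention $W_0=0$, such that $W^n(T)=\bar U_n(0,T)$.

Set $Z=U_n-W^n$, $\psi=r\bar Z$, $\theta=(p-1)/2$ and $\nu_0=\nu+\theta>3/2$. We claim that
$$\|\vec{\bar Z}(t)\|_R\lesssim R^{-\nu_0},\qquad\|\vec Z(t)\|_R\lesssim R^{-\nu}\qquad(|t|\le mT,\ 1\le R\le T). \tag{6.1}$$

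Let $R_0\le R\le2(m+1)T$, with $R_0$ large. By (4.4), both $U_n$ and $W^n$ are $O(R^{-1/2})$ in $X(\Gamma(t,R))$. Applying (2.1) to $Z$ gives
$$\|\Box Z\|_{N(\Gamma(t,R))}\lesssim R^{-\theta}\|\vec Z(t)\|_R .$$
The nonradial part of $\vec Z(t)$ is $O(R^{-\nu})$ in $\|\cdot\|_R$, by (4.3) and $\alpha<1$. The radial part satisfies
$$\|\vec{\bar Z}(t)\|_R^2=4\pi\big(\|\partial_{t,r}\psi\|_{L^2(R,\infty)}^2+R^{-1}\psi(t,R)^2\big).$$
Using (3.3) and absorbing, we get
$$\|\partial_{t,r}\psi(t)\|_{L^2(R,\infty)}+\|\Box Z\|_{N(\Gamma(t,R))}\lesssim R^{-\theta-1/2}|\psi(t,R)|+R^{-\nu_0}. \tag{6.2}$$

Since $\psi(0,T)=0$, (6.2) and the energy estimate for $\bar Z$ in $\Gamma(0,T)$ give
$$|\psi(t,R)|\lesssim T^{1/2-\nu_0}\qquad\big(|t|\le mT,\ (m+1)T\le R\le2(m+1)T\big).$$
Estimate (6.2) also gives
$$|\psi(t,R)-\psi(t,2R)|\lesssim R^{-\theta}|\psi(t,R)|+R^{1/2-\nu_0}.$$
The factors $R^{-\theta}$ are summable over dyadic $R\ge R_0$. Iterating inward gives $|\psi(t,R)|\lesssim R^{1/2-\nu_0}$. With (6.2), this proves (6.1).

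At $t=0$, (6.1) gives $\limsup_n(\kappa_n/R)^{1/2}\lesssim R^{-\nu}$ for all large $R$. Hence $\kappa_n\to0$.

**Step 2: limits at slow times.** Let $s_n\to s$. A subsequence of $U_n(T_ns_n+\cdot)$ converges to some $Q\in\mathcal N$. This limit obeys (4.3) and (4.4) with the constant $\mu_s=\max(1,|s|)^\alpha$ in place of $\mu$. By Lemma 4.2, $Q$ is stationary.

By (6.1) and $\kappa_n\to0$, we have $r\bar Q\to0$ at infinity. Integrating the second bound of (4.4) from infinity and using (4.3), we get $e_Q(R)\le C\min(1,(\mu_s/R)^\nu)$. As $\nu>1$,
$$\|\Lambda Q\|_2\le C\mu_s,\qquad\text{with $C$ independent of $s$ and $m$.} \tag{6.3}$$

By (4.6), $\Omega(Q)=0$ for every $\chi$. So $\mathcal E(Q)$ and $Q_r^2+QQ_r/(2r)$ have the same spherical means. Since $\int rQQ_r=-\frac32\int Q^2$,
$$\int|x|^2\mathcal E(Q)-\tfrac12Q^2=\int r^2Q_r^2-\tfrac54Q^2=\|\Lambda Q\|_2^2. \tag{6.4}$$

**Step 3: the virial identities in slow time.** Take $\chi=\chi_0(|x|/T)$, where $0\le\chi_0\le1$, $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$. Evaluating at time $t=Ts$, define
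$$y_n(s)=\mathcal I(U_n)-\mathcal I(W^n),\qquad z_n(s)=\int\chi(\Lambda Z)^2,\qquad h_n(s)=T\|\chi^{1/2}\partial_tU_n\|_2 .$$

Expand $y_n$ and $\Omega(U_n)=\Omega(U_n)-\Omega(W^n)$ in $Z$. Because $W^n$ and the weights are radial, the linear terms involve only $\bar Z$. Now use (6.1) with the Hardy and Hardy–Sobolev inequalities. For $1\le R\le T$, the annulus $|x|\simeq R$ contributes
$$O\big(R^2(R^{-1/2-\nu_0}+R^{-2\nu})\big)=O(R^{2-2\nu})$$
to $y_n$ and to $z_n$. The same bound with $R=T$ holds for the contribution of the whole region $|x|>T$, and for $T^2\Omega(U_n)$. A ball $|x|<\eta\le1$ contributes $O(\eta^2)$.

Thus $y_n$ is locally uniformly bounded. By (4.6),
$$y_n''=2h_n^2+o(1)\quad\text{locally uniformly.} \tag{6.5}$$
In the situation of Step 2, these tail bounds, (3.8), $\kappa_n\to0$ and (6.4) show that
$$y_n(s_n)\to\|\Lambda Q\|_2^2\quad\text{and}\quad z_n(s_n)\to\|\Lambda Q\|_2^2. \tag{6.6}$$
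In particular, $y_n-z_n\to0$ locally uniformly.

Let $d_n(s)=2\int\chi\bar Z\,\Lambda W^n$. Since $\nu_0>3/2$,
$$|d_n|\lesssim\kappa_n^{1/2}\sum_{R\text{ dyadic}}R^{3/2}\min(1,R^{-\nu_0})\to0 .$$
By (4.6) and Cauchy–Schwarz,
$$|(y_n+d_n)'|=2T\Big|\int\chi\,\partial_tU_n\,\Lambda Z\Big|\le2h_n\sqrt{z_n}. \tag{6.7}$$

**Step 4: the contradiction.** By (6.5), a subsequence of $y_n$ converges locally uniformly on $\mathbb R$ to a convex function $y$. Also $h_n$ is bounded in $L^2_{\rm loc}$, so we may assume $h_n\rightharpoonup h$. By (6.6), $y\ge0$ and $z_n\to y$ locally uniformly. Passing to the limit in (6.5) and (6.7) gives
$$y''\ge2h^2,\qquad|y'|\le2h\sqrt y .$$
Thus $2yy''\ge(y')^2$ as measures. It follows that $\sqrt{y+\eta}$ is convex for every $\eta>0$, and so $\sqrt y$ is convex.

By (6.3) and (6.6), $\sqrt{y(s)}\le C\max(1,|s|)^\alpha$. A convex function of sublinear growth on $\mathbb R$ is constant. Since $\vec U_n(0)\rightharpoonup0$, we have $y(0)=0$. Hence $y\equiv0$.

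On the other hand, there are $|s_n|\le1$ such that the outer scale of $U_n$ at time $T_ns_n$ lies in $[\frac12,1]$. By (3.8), the corresponding limit $Q$ is nonzero. A nonzero $\dot H^1$ function is not homogeneous, so $\Lambda Q\ne0$. By (6.6), $y\not\equiv0$. This contradiction proves Theorem 2. ∎

## 7. Proofs of Theorem 1 and Corollary 3

**The radiation.** If $T_+=\infty$, let $\vec v(0)$ be the weak limit of $S(-t)\vec u(t)$ as $t\to\infty$. It exists by (2.3).

If $T_+<\infty$, then $\vec u(t)$ has a weak limit at $T_+$, because $\partial_t\vec u$ is bounded in $L^2\times\dot H^{-1}$. Let $v$ be the free wave with this value at $T_+$, and extend $u$ by $v$ for $t\ge T_+$. By Lemma 2.1(a), $u$ is a weak solution on $[0,T_+]$.

In both cases extend $u$ to $t<0$ as a free wave. Then $\Box u=1_{(0,T_+)}F(u)$ on $\mathbb R^{1+3}$. Put $w=u-v$ and fix $t_n\to T_+$.

**The profiles.** Call a sequence $\lambda_n>0$ *admissible* if $T_+=\infty$ or $\lambda_n\to0$. For such a sequence consider
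$$u_n=\lambda_n^{1/2}u(t_n+\lambda_nt,\lambda_nx).$$
Lemma 2.1(a),(b), the compactness in (d), and (2.3) remain valid for these extended functions. The same rescalings of a fixed free wave tend weakly to zero, as is clear in the translation representation.

A subsequential limit $U$ of $u_n$ therefore vanishes outside the limit of the rescaled intervals $(0,T_+)$. So $U$ is a weak solution on all of $\mathbb R$. Letting $t'\to\pm\infty$ in (2.3), and then $n\to\infty$, shows that $U\in\mathcal N$. By Theorem 2, $U$ is a stationary solution $Q$. If $Q\ne0$, the limit interval must be $\mathbb R$, that is, $\lambda_n\ll\min(t_n,T_+-t_n)$.

By the Hardy–Sobolev inequality, nonzero stationary solutions satisfy $\|\nabla Q\|_2\ge c>0$. Limits $Q^j$ at scales whose pairwise ratios tend to $0$ or $\infty$ satisfy $\sum\|\nabla Q^j\|_2^2\le M^2$. After finitely many extractions we thus obtain a maximal family $\lambda_n^1\ll\dots\ll\lambda_n^J$ with nonzero limits $Q^j$. Maximality means that, along any further subsequence, every admissible scale separated from these has limit zero.

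**Reduction to a source estimate.** We choose times $\tau_n<t_n$ such that
$$\|\vec w(\tau_n)\|_{t_n-\tau_n}\to0,\qquad t_n-\tau_n\ge\min(t_n,T_+-t_n).$$
If $T_+=\infty$, take $\tau_n=0$. If $T_+<\infty$, Lemma 2.1(c) gives
$$\|\vec w(\tau)\|_{T_+-\tau}\le\|F(u)\|_{N(\Gamma(T_+,0)\cap\{\tau<t<T_+\})}\to0\quad\text{as }\tau\to T_+,$$
so it suffices to let $\tau_n\to T_+$ slowly enough.

Set $G_n(t)=\big(1_{(\tau_n,T_+)}F(u)\big)(t_n+t)$. Let $f$ be a unit vector in the range of $\pi^\pm$, and let $\varphi$ be its free wave. As in (3.5),
$$\langle\vec w(t_n),f\rangle=-\int_0^{\pm\infty}\!\!\int G_n\varphi_t\,dx\,dt+o(1),$$
uniformly in $f$. For the plus sign there is no error, by the definition of $v$. For the minus sign the error is at most $\|\vec w(\tau_n)\|_{t_n-\tau_n}$.

Subtract (3.5) for each $Q^j_{\lambda_n^j}$ and use $\pi^++\pi^-=1$. This gives
$$\Big\|\vec w(t_n)-\sum_j\big(Q^j_{\lambda_n^j},0\big)\Big\|_{\mathcal H}\lesssim\Big\|G_n-\sum_jF\big(Q^j_{\lambda_n^j}\big)\Big\|_{N(\Gamma(0,0))}+o(1). \tag{7.1}$$

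**Conclusion.** Split $\Gamma(0,0)$ into the sets $B_i$ of Lemma 2.1(c), and put $a_{n,i}=\|G_n\|_{N(B_i)}^{1/p}$. Then $\sum_ia_{n,i}^2\lesssim1$. Call $i$ *$m$-far* if $|i-\log_2\lambda_n^j|>m$ for all $j$. We have
$$\lim_{m\to\infty}\limsup_{n\to\infty}\ \sup_{i\ m\text{-far}}a_{n,i}=0 .$$
At admissible scales this follows from maximality and Lemma 2.1(d). If $T_+<\infty$ and $2^i$ stays bounded below, it follows from $T_+-\tau_n\to0$.

Since $p>2$, the sum of $a_{n,i}^p$ over the $m$-far indices tends to zero in the same double limit. So does the contribution of the $F(Q^j_{\lambda_n^j})$ on these sets, by Lemma 2.1(c).

For fixed $m$, boundedly many indices remain. Near the scale $\lambda_n^j$, we have $G_n-F(Q^j_{\lambda_n^j})\to0$ in $N(B_i)$ by Lemma 2.1(d), and the other profiles contribute $o(1)$. Thus the right side of (7.1) tends to zero. This proves Theorem 1. ∎

*Proof of Corollary 3.* At a finite endpoint of the lifespan, the local theory and compactness force the scale to tend to $0$. Then $\vec u(t)\rightharpoonup0$, and we extend $u$ by zero. At an infinite endpoint, compactness and the translation representation give $S(-t)\vec u(t)\rightharpoonup0$. By Lemma 2.1(a) the resulting function is a weak solution on $\mathbb R$, and Theorem 2 applies. ∎
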